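\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title[Ergodic cocycles and the first $\ell^2$-Betti number]{On ergodic cocycles for groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\car}{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\RR}{{\mathcal R}}
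\newcommand{\WW}{{\mathcal W}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bet}{\beta_1^{(2)}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}

\begin{abstract}
We determine the locally compact groups which are ranges of ergodic cocycles for the probability measure-preserving actions of a finitely presented group with positive first $\ell^2$-Betti number: every second countable group occurs. In particular, such a group maps measurably onto a free group, whether or not it has finite quotients. We also show that for its Bernoulli shift every compact connected second countable group is the range of a weakly mixing cocycle. Both proofs start from the Gaussian cocycles of Parthasarathy and Schmidt.
\end{abstract}

\maketitle

\section*{Introduction}

In Mackey's approach to ergodic theory \cite{mackey} a cocycle for a measure-preserving action plays the part of a homomorphism, and a cocycle whose skew product is ergodic plays the part of a homomorphism with dense image. The measurable form of the problem of finding the quotients of a countable group $\G$ is therefore the \emph{range problem}: which locally compact groups receive an ergodic cocycle from a probability measure-preserving action of $\G$? For $\G = \Z$ these are exactly the amenable groups \cite{zimmeramen, golodets}. For higher rank lattices, and more generally for groups with property (T), the possibilities are severely restricted \cite{zimmerbook, adamsspatzier}. Much less is known in between. A group without property (T) has actions with hyperfinite quotients \cite{connesweiss, jonesschmidt}, but these can only produce amenable ranges.

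The decisive range is the free group, since its homomorphic images are dense in all the others. Recall that $\G$ is \textbf{large} if a subgroup of finite index surjects onto a nonabelian free group. Let us call $\G$ \textbf{measurably large} if it has a free, ergodic, probability measure-preserving action with an ergodic cocycle into $\F_\infty$. Baumslag and Pride \cite{baumslagpride} showed that a group with two more generators than relators is large. Such a group has positive first $\ell^2$-Betti number, and in the presence of enough finite quotients this weaker condition suffices.
\\

\noindent
{\bf Lackenaby's Largeness Theorem} (\cite{lackenabydetect}). Let $\G$ be a finitely presented group which is residually a finite $p$-group. If $\bet(\G) > 0$ then $\G$ is large.
\\

Some residual hypothesis is needed here, as a finitely presented group with $\bet(\G) > 0$ may have no proper subgroup of finite index. One can then ask, as Gaboriau and Lyons did for von Neumann's problem \cite{gaboriaulyons}, whether the measurable statement holds without it. Our first result is that it does. This solves the range problem for all finitely presented groups with positive first $\ell^2$-Betti number.

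\begin{thm}\label{thm:large}
Let $\G$ be a finitely presented group with $\bet(\G) > 0$. Every ergodic probability measure-preserving action of $\G$ has a free ergodic extension $\G \car (Z, \zeta)$ which admits an ergodic cocycle into $\F_\infty$, and hence into every locally compact second countable group.
\end{thm}

As a consequence these groups split in the measurable category, even when they do not split as groups.

\begin{cor}\label{cor:split}
The orbit equivalence relation of $\G \car (Z, \zeta)$ is a semidirect product $\RR_0 \rtimes \F_\infty$ with $\RR_0$ ergodic. In particular, $L^\infty(Z) \rtimes \G$ is the crossed product of a $\mathrm{II}_1$ factor by an action of $\F_\infty$.
\end{cor}

The outline of the proof is that of Lackenaby \cite{lackenabychar, lackenabydetect}: one cuts the Cayley complex along a sparse set, finds abelian cocycles which vanish near the cut, and lets different sides of the cut contribute to different free factors. Finite covers supply both the cut and the cocycles in his argument. Here both come from the construction of Parthasarathy and Schmidt \cite{parthasarathyschmidt}, which turns a Hilbert space cocycle into a circle-valued cocycle for a Gaussian action. We use it twice, the second time for Hilbert space cocycles which depend on the outcome of the first.

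Our second subject is the range problem for the Bernoulli shift. By Popa's cocycle superrigidity theorems \cite{popa07, popa08}, for many groups every cocycle for this action with compact or countable target is cohomologous to a homomorphism. Peterson and Sinclair \cite{petersonsinclair} showed that this fails when $\bet(\G) > 0$, because the circle-valued Gaussian cocycles do not untwist. Nonabelian examples are easily found when the orbit equivalence relation is a free product. To our knowledge it was not known whether the $\ell^2$-Betti number forces the existence of any cocycle into $SU(2)$ other than those which come from homomorphisms or from proper closed subgroups.

\begin{thm}\label{thm:bernoulli}
Let $\G$ be a finitely presented group with $\bet(\G) > 0$, and let $K$ be a compact connected second countable group. The Bernoulli shift $\G \car [0,1]^\G$ admits a cocycle into $K$ whose skew product is weakly mixing.
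\end{thm}

The closest earlier work is that of Shlyakhtenko \cite{shlyakhtenko}, who recently gave a free probability version of the Parthasarathy--Schmidt construction in order to compute free entropy dimension. We use his existence theorem for $\ell^2$-cocycles with good decay, and Section \ref{sec:brownian} adapts his construction and his Gronwall argument from free unitary Brownian motion to Brownian motion on $K$. The additional step is the mixing estimate of Section \ref{sec:compact}.

Two questions are left unanswered. We do not know whether finite presentation can be removed from either theorem, and we do not know whether Theorem \ref{thm:bernoulli} has an analogue for noncompact groups such as $SL_2(\R)$.

\section{Preliminaries}

We collect the facts which we need about cocycles, Gaussian actions and closed forms. All actions of $\G$ preserve a probability measure on a standard Borel space, except for skew products by noncompact groups, and null sets are ignored. For a function $f$ on such a space we write $\sigma_g(f)(x) = f(g^{-1}x)$. We set $\T = \R/\Z$ and $\N = \{1, 2, \dots\}$.

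\subsection{Cocycles and skew products}

\begin{defn}
Let $\G \car X$ be an action and $G$ a locally compact second countable group. A \textbf{cocycle} is a family of measurable maps $\omega_g : X \to G$ with $\omega_{gh} = \omega_g \sigma_g(\omega_h)$. Its \textbf{skew product} is the action on $X \times G$, with Haar measure on $G$, given by
$$
g^{-1}(x, k) = (g^{-1}x, \omega_g(x)^{-1}k).
$$
The cocycle is \textbf{ergodic} if its skew product is.
\end{defn}

We will use Hopf's equivalence lemma, which is proved by exhaustion (cf. \cite{kechrismiller}). It concerns a countable measure-preserving equivalence relation $\RR$ on a finite measure space. If two sets have the same conditional expectation onto the $\RR$-invariant functions, then there is a measure-preserving bijection between them whose graph lies in $\RR$.

\subsection{Gaussian actions}

Let $J$ be a countable set on which $\G$ acts freely, and let $\lambda$ be the permutation representation on $\ell^2_\R(J)$. The associated \textbf{Gaussian action} is the shift on $\R^J$ with the product of standard Gaussian measures. It is a Bernoulli shift, so for infinite $\G$ it is free and mixing. For $w \in \ell^2_\R(J)$ the random variable $\widehat w(x) = \sum_j w(j) x_j$ is Gaussian with variance $\|w\|^2$, and $\sigma_g(\widehat w) = \widehat{\lambda_g w}$.

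The next lemma is a form of the fact that the Parthasarathy--Schmidt cocycle of an unbounded Hilbert space cocycle does not untwist (cf. \cite{schmidtrigid} and Section 3 of \cite{petersonsinclair}).

\begin{lem}\label{lem:gaussian}
For $\xi, \eta \in L^2(\R^J)$ we have $\sup_{g \in \G} |\ip{e^{i \widehat w} \sigma_g(\xi)}{\eta}| \to 0$ as $\|w\| \to \infty$.
\end{lem}

\begin{proof}
The functions $e^{i\widehat u}$ span a dense subspace, so we may assume $\xi = e^{i \widehat u}$ and $\eta = e^{i \widehat v}$. The inner product then equals $\exp(-\|w + \lambda_g u - v\|^2/2)$.
\end{proof}

\subsection{Closed forms}\label{sec:forms}

From now on $\G$ is a finitely presented group with $\beta = \bet(\G) > 0$. In particular it is infinite. Fix a finite symmetric generating set $S$, with word length $|\cdot|$, and a finite set of defining relators. We write these as positive words in $S$, include among them the words $ss^{-1}$, and let $L$ be their maximal length.

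The Cayley graph has edge set $E = \G \times S$, where $(g, s)$ runs from $g$ to $gs$. If the edges are labeled by elements of a group, and the product of the labels along each relator loop is trivial, then so is the product along every loop. Thus measurable maps $\omega_s : X \to G$, $s \in S$, extend to a cocycle provided that for each relator $s_1 \cdots s_n$ we have
\begin{equation}\label{eq:relator}
\omega_{s_1}(x)\, \omega_{s_2}(s_1^{-1}x) \cdots \omega_{s_n}((s_1 \cdots s_{n-1})^{-1}x) = 1.
\end{equation}

An element of $\ell^2(E)$ is a \textbf{closed form} if its sum along every relator loop is zero. Let $P$ be the orthogonal projection onto the closed forms. For $g \in \G$ let $p_g \in \ell^2(E)$ be the sum of the edges of a geodesic from $e$ to $g$. Then $\|p_g\| \leq |g|$, and $Pp_g$ does not change if the geodesic is replaced by another path with the same endpoints.

Given an action $\G \car (Y, \nu)$, an \textbf{equivariant field} is a bounded measurable map $y \mapsto T_y \in B(\ell^2 E)$ with $T_{gy} = \lambda_g T_y \lambda_g^*$. These fields form a finite von Neumann algebra with trace
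$$
\Tr(T) = \sum_{s \in S} \int \ip{T_y \delta_{(e,s)}}{\delta_{(e,s)}} \, d\nu(y).
$$
The closed forms are identified with the cocycles into the regular representation, so the constant field $P$ has $\Tr(P) = 1 + \beta$ (see \cite{petersonthom}, or formula (2.3) in \cite{shlyakhtenko}). For $A \subset Y$ let $\chi_A$ be the field of projections onto the edges $(g, s)$ with $g^{-1}y \in A$. Then
\begin{equation}\label{eq:traces}
\Tr(\chi_A) = |S| \nu(A), \qquad \Tr(\chi_A P) = (1 + \beta)\nu(A).
\end{equation}
All fields of projections below commute with complex conjugation. If $Q \leq P$ is such a field, then
\begin{equation}\label{eq:hilbertcocycle}
Q_y p_{gh} = Q_y p_g + \lambda_g Q_{g^{-1}y} p_h .
\end{equation}

\begin{lem}\label{lem:span}
Let $v : A \to \ell^2(E)$ be measurable, and let $R_y$ be the projection onto the closed span of $\{\lambda_g v(g^{-1}y) : g^{-1}y \in A\}$. Then $\Tr(R) \leq \nu(A)$.
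\end{lem}

\begin{proof}
After multiplying by a positive function we may assume $\|v(y)\| \leq 1$. Let $v_n$ be the restriction of $v$ to the $n$th member of an exhaustion of $E$ by finite sets, and let $R_n$ be the corresponding field. Fix $s_0 \in S$. There is an equivariant field which sends $\delta_{(g, s_0)}$ to $\lambda_g v_n(g^{-1}y)$ when $g^{-1}y \in A$, and sends all other basis vectors to $0$. Its left support is $R_n$ and its right support has trace at most $\nu(A)$, so $\Tr(R_n) \leq \nu(A)$. Since $R_n R \to R$ strongly, $\Tr(R) = \lim_n \Tr(R R_n R) \leq \nu(A)$.
\end{proof}

\section{Localization}

In this section $\G \car (Y, \nu)$ is a free action. We show that an almost invariant subset of $Y$ carries closed forms which do not come from bounded cocycles, and we then exponentiate them.

\subsection{Closed forms supported on a set}

For $A \subset Y$ put
$$
A^\circ = \{ y : g^{-1}y \in A \text{ whenever } |g| \leq L \}, \qquad \partial A = Y \setminus (A^\circ \cup (A^c)^\circ),
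$$
and let $P^A = P \wedge \chi_{A^\circ}$. Once $y$ is fixed, we say that a vertex $g$ lies in $A$ if $g^{-1}y \in A$. The definition is made so that the following holds.
\begin{equation}\label{eq:loop}
\text{If a relator loop has a vertex in $A^\circ$, then all of its vertices lie in $A$.}
\end{equation}

The next estimate is the von Neumann dimension analogue of a count in \cite{lackenabychar}. See also Lemma 2.6 in \cite{shlyakhtenko}.

\begin{lem}\label{lem:local}
$\Tr(P^A) \geq (1 + \beta)\nu(A) - |S|\nu(\partial A)$.
\end{lem}

\begin{proof}
Let $Q = P \wedge (1 - \chi_{\partial A})$, so that $\Tr(Q) \geq 1 + \beta - |S|\nu(\partial A)$. Suppose $\eta$ is in the range of $Q_y$. By (\ref{eq:loop}), on each relator loop the form $(\chi_{A^\circ})_y \eta$ either vanishes or agrees with $\eta$, and hence it is closed. It follows that $Q = P^A + P^{A^c}$. By (\ref{eq:traces}),
$$
\Tr(P^{A^c}) = \Tr(\chi_{A^c} P^{A^c}) \leq \Tr(\chi_{A^c} P) = (1 + \beta)(1 - \nu(A)),
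$$
and we subtract.
\end{proof}

For $y \in A$ the \textbf{cluster} $\G_A(y)$ is the set of $g \in \G$ which are joined to $e$ by a path with all vertices in $A$. The pairs $(y, g^{-1}y)$ with $g \in \G_A(y)$ form an equivalence relation $\RR_A$ on $A$.

\begin{defn}
A set $D \subset A$ is \textbf{$A$-bounded} if $\nu(D) > 0$ and
$$
\sup \{ \|P^A_y p_g\| : y \in D, \ g \in \G_A(y), \ g^{-1}y \in D \} < \infty .
$$
\end{defn}

\begin{prop}\label{prop:core}
If $\Tr(P^A) > \nu(A)$, then there is an $\RR_A$-invariant set $A' \subset A$ of positive measure which contains no $A$-bounded set.
\end{prop}

\begin{proof}
Take a maximal family of $A$-bounded sets with pairwise disjoint $\RR_A$-saturations. It is countable. Let $D$ be its union, and let $A'$ be the complement in $A$ of the saturation of $D$. We must show that $\nu(A') > 0$.

Suppose not. For almost every $y \in A$ the set
$$
\Sigma_y = \{ P^A_y p_g : g \in \G_A(y), \ g^{-1}y \in D \}
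$$
is then nonempty. It has finite diameter by (\ref{eq:hilbertcocycle}), because the class of $y$ meets only one member of the family. Let $v(y)$ be its circumcenter. The map $v$ is measurable, since $v(y)$ is the limit of any minimizing sequence for $u \mapsto \sup_{w \in \Sigma_y} \|u - w\|$, and such a sequence can be chosen measurably from a countable dense set.

If $y$ and $s^{-1}y$ are in $A$, then (\ref{eq:hilbertcocycle}) gives $\Sigma_y = P^A_y \delta_{(e,s)} + \lambda_s \Sigma_{s^{-1}y}$, so that
$$
P^A_y \delta_{(e,s)} = v(y) - \lambda_s v(s^{-1}y).
$$
The range of $P^A_y$ is spanned by the images of the edges which start in $A^\circ$, and both ends of such an edge lie in $A$. By equivariance this range is contained in the closed span of $\{ \lambda_g v(g^{-1}y) : g^{-1}y \in A \}$. Lemma \ref{lem:span} now gives $\Tr(P^A) \leq \nu(A)$, a contradiction.
\end{proof}

\subsection{Circle extensions}\label{sec:circle}

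Let $\Omega = \R^E$ be the Gaussian action, and let $Q \leq P$ be an equivariant field of projections. By (\ref{eq:hilbertcocycle}) the formula
$$
b_g(y, x) = \widehat{Q_y p_g}(x)
$$
defines a real-valued cocycle for $\G \car Y \times \Omega$. Given $I \subset \N$ and positive numbers $t = (t_j)_{j \in I}$, we let $Y(Q, t)$ be the space $Y \times \Omega^I \times \T^I$ with the product measure and the action
$$
g^{-1}\big(y, (x_j), (\theta_j)\big) = \big(g^{-1}y, (g^{-1}x_j), (\theta_j - t_j b_g(y, x_j))\big).
$$
Define $\e_j : Y(Q,t) \to \{0, 1\}$ to be $0$ when $\theta_j \in [0, 1/2)$, and $1$ otherwise. A rotation by $u$ changes $\e_j$ with probability at most $2|u|$, and $b_g(y, \cdot)$ has variance at most $|g|^2$. Therefore, when $y$ and the coordinates with index different from $j$ are held fixed,
\begin{equation}\label{eq:flip}
\operatorname{Prob}\big(\e_j(g^{-1}z) \neq \e_j(z)\big) \leq 2 t_j |g|.
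\end{equation}

For $A \subset Y$ we write $\tilde A$ for the preimage of $A$ in $Y(Q,t)$. We write $\tilde\RR_A$ for the equivalence relation on $\tilde A$ which consists of the pairs $(z, g^{-1}z)$ with $g \in \G_A(y)$, where $y$ is the image of $z$.

\begin{prop}\label{prop:circle}
Suppose $Q\chi_A = P^A$, and let $A' \subset A$ be as in Proposition \ref{prop:core}.
\begin{enumerate}
\item Every bounded $\tilde\RR_A$-invariant function on $\tilde A'$ is independent of $\theta \in \T^I$.
\item If $\G \car Y$ is ergodic, then so is $\G \car Y(Q,t)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take an invariant function, and let $\xi_y \in L^2(\Omega^I)$, $y \in A'$, be its Fourier coefficient at a nontrivial character $m = (m_j)$ of $\T^I$. For $g \in \G_A(y)$ we may compute $Q_y p_g$ along a path in $A$, which gives $Q_y p_g = P^A_y p_g$. Invariance thus means that
$$
\xi_y = e^{i \widehat w} \sigma_g(\xi_{g^{-1}y}), \qquad w = (-2\pi m_j t_j P^A_y p_g)_{j \in I} \in \ell^2_\R(E \times I).
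$$
Suppose $\xi \neq 0$. The function $\|\xi_y\|$ is $\RR_A$-invariant, so we may assume that it equals $1$ on its support. By separability there are $\xi_0 \in L^2(\Omega^I)$ and a set $D \subset A'$ of positive measure on which $\|\xi_y\| = 1$ and $\|\xi_y - \xi_0\| < 1/4$. If $y, g^{-1}y \in D$ and $g \in \G_A(y)$, then
$$
|\ip{e^{i\widehat w} \sigma_g(\xi_0)}{\xi_0}| \geq 1 - \tfrac14 - \tfrac54 \cdot \tfrac14 > 0 .
$$
By Lemma \ref{lem:gaussian} this bounds $\|w\|$, which is a fixed nonzero multiple of $\|P^A_y p_g\|$. Hence $D$ is $A$-bounded, which is impossible. This proves (1).

For (2), let $f$ be a bounded $\G$-invariant function. The set of $y$ over which $f$ is independent of $\theta$ is $\G$-invariant and contains $A'$, so it is conull. Thus $f$ is an invariant function on $Y \times \Omega^I$. This is the product of an ergodic action and a mixing one, so $f$ is constant.
\end{proof}

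\section{Measurable largeness}

We can now prove Theorem \ref{thm:large} and its corollary. We first produce the cut.

\begin{lem}\label{lem:colors}
Every ergodic action of $\G$ has a free ergodic extension $(Y, \nu)$ with a partition $Y = \bigsqcup_{i \in \N} A_i$ such that $\Tr(P^{A_i}) > \nu(A_i)$ for all $i$.
\end{lem}

\begin{proof}
Let $X$ be the product of the given action with $\Omega$, which is free and ergodic. Put $Y = X(P, \delta)$, where $\delta = (\delta_j)_{j \in \N}$ is summable. Since $\Tr(P) > 1$, Propositions \ref{prop:core} and \ref{prop:circle} apply with $A = X$ and show that $Y$ is ergodic. Let
$$
A_i = \{ \e_1 = \dots = \e_{i-1} = 0, \ \e_i = 1 \},
$$
so that $\nu(A_i) = 2^{-i}$. If $y \in A_i \setminus gA_i$, then for some $j \leq i$ we have $\e_j(g^{-1}y) \neq \e_j(y)$, while the other $i - 1$ digits of $y$ have prescribed values. By (\ref{eq:flip}),
$$
\nu(A_i \,\triangle\, gA_i) = 2\nu(A_i \setminus gA_i) \leq 8|g| \nu(A_i) \sum_j \delta_j .
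$$
We have $\partial A_i \subset \bigcup_{|g| \leq L} A_i \triangle gA_i$. So if $\sum_j \delta_j$ is small enough, then $|S|\nu(\partial A_i) < \beta \nu(A_i)$ for all $i$, and Lemma \ref{lem:local} finishes the proof.
\end{proof}

Fix such a partition, and sets $A_i' \subset A_i$ as in Proposition \ref{prop:core}. The projections $P^{A_i}$ are pairwise orthogonal, and $Q = \sum_i P^{A_i} \leq P$ satisfies $Q\chi_{A_i} = P^{A_i}$. For a summable sequence $t = (t_k)_{k \in \N}$ let $(Z, \zeta) = Y(Q, t)$. This action is free, and it is ergodic by Proposition \ref{prop:circle}. By (\ref{eq:flip}) and the Borel--Cantelli lemma the sum
$$
n_g(z) = \sum_{k \in \N} \big( \e_k(g^{-1}z) - \e_k(z) \big)
$$
has finitely many nonzero terms, and so it defines a cocycle into $\Z$. The following lemma makes $1$ an essential value on each of the sets $\tilde A_i'$, in the sense of Schmidt \cite{schmidtbook}. The use of a rapidly converging sum of coboundaries for this purpose is classical.

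\begin{lem}\label{lem:essential}
The sequence $t$ can be chosen with the following property. For each $i$ and each $C \subset \tilde A_i'$ of positive measure, there is a set of positive measure of points $z \in C$ for which some $g \in \G_{A_i}(y)$ satisfies $g^{-1}z \in C$ and $n_g(z) = 1$.
\end{lem}

\begin{proof}
The measure space $Z$ does not depend on $t$. Let $Z_k = Y \times \Omega^k \times \T^k$ be its factors, with $Z_0 = Y$. Choose indices $i_k$ and $Z_{k-1}$-measurable sets $C_k \subset \tilde A_{i_k}'$ such that, for every $i$, the sets $C_k$ with $i_k = i$ are dense in the measure algebra of $\tilde A_i'$. We define $t_k$ and integers $1 = r_0 \leq r_1 \leq \cdots$ by induction.

At step $k$ set $t_k = 2^{-k}/(8r_{k-1})$, which determines the action on $Z_k$, and write $i = i_k$. Partition $C_k$ according to the values of $\e_1, \dots, \e_{k-1}$, and cut each piece in two according to the value of $\e_k$. Rotation of $\theta_k$ by $1/2$ exchanges the two halves. By Proposition \ref{prop:circle} it fixes all $\tilde\RR_{A_i}$-invariant functions on the part of $Z_k$ over $A_i'$. Hopf's lemma therefore matches the halves of each piece. We obtain a measure-preserving bijection
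$$
\varphi_k : C_k \cap \{\e_k = 0\} \to C_k \cap \{\e_k = 1\}, \qquad \varphi_k(z) = g(z)^{-1}z, \quad g(z) \in \G_{A_i}(y),
$$
which preserves $\e_1, \dots, \e_{k-1}$. Choose $r_k \geq r_{k-1}$ so that $|g(z)| \leq r_k$ on a set of measure at least $\zeta(C_k)/3$. This completes step $k$.

The same formula defines a measure-preserving lift of $\varphi_k$ to $Z$. Over a point of $Z_k$ with $|g(z)| \leq r_k$, the probability that this lift changes some $\e_j$ with $j > k$ is at most $2r_k \sum_{j > k} t_j \leq 1/4$, by (\ref{eq:flip}). Hence $n_{g(z)}(z) = 1$ on a subset of $C_k$ of measure at least $\zeta(C_k)/4$.

Given $C \subset \tilde A_i'$, choose $k$ with $i_k = i$ and $\zeta(C \triangle C_k) < \zeta(C)/10$. The points $z$ of that subset for which $z$ and $\varphi_k(z)$ both lie in $C$ have measure at least $\frac{9}{40}\zeta(C) - \frac{2}{10}\zeta(C) > 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
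Choose $t$ as in Lemma \ref{lem:essential}, and let $a_1, a_2, \dots$ be free generators of $\F_\infty$. For $s \in S$ define
$$
\omega_s(z) = a_i^{\,n_s(z)} \ \text{ if } z \in \tilde A_i', \qquad \omega_s(z) = 1 \ \text{ if } z \notin \bigcup_i \tilde A_i'.
$$
We verify (\ref{eq:relator}). If $y \notin \bigcup_i A_i^\circ$, then $Q_y \delta_{(e,s)} = 0$, so that $b_s(y, \cdot) = 0$ and $n_s(z) = 0$. Thus a relator loop with no vertex in $\bigcup_i A_i^\circ$ has only trivial labels. If the loop has a vertex in $A_i^\circ$, then by (\ref{eq:loop}) it lies in a single cluster of $A_i$, and so either all or none of its vertices lie in $A_i'$. In the second case its labels are trivial. In the first case their product is $a_i$ raised to the sum of $n$ along the loop, and this sum is zero. Hence $\omega$ extends to a cocycle into $\F_\infty$. For $z \in \tilde A_i'$ and $g \in \G_{A_i}(y)$ we have $\omega_g(z) = a_i^{\,n_g(z)}$.

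Let $\Phi$ be the indicator function of an invariant subset of $Z \times \F_\infty$, and consider the subgroups
$$
H_z = \{ a \in \F_\infty : \Phi(z, aw) = \Phi(z, w) \text{ for all } w \in \F_\infty \}.
$$
Invariance of $\Phi$ gives $H_{g^{-1}z} = \omega_g(z)^{-1} H_z \omega_g(z)$.

We claim that $a_i \in H_z$ for almost every $z \in \tilde A_i'$. If not, there are $w \in \F_\infty$, $u \in \{0,1\}$ and a set $C \subset \tilde A_i'$ of positive measure on which $\Phi(z, w) = u$ and $\Phi(z, a_i^{-1}w) = 1 - u$. For $z$ and $g$ as in Lemma \ref{lem:essential} we get
$$
u = \Phi(z, w) = \Phi(g^{-1}z, a_i^{-1}w) = 1 - u,
$$
which proves the claim.

It follows that $\omega_s(z) \in H_z$ for every $s \in S$ and almost every $z \in Z$, and so $H_{s^{-1}z} = H_z$. By ergodicity $H_z$ is almost everywhere equal to a fixed subgroup. This subgroup contains every $a_i$, since each $A_i'$ has positive measure. Thus $\Phi$ does not depend on $w$, and it is therefore constant. So $\omega$ is ergodic.

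Finally, let $G$ be locally compact and second countable, and let $\rho : \F_\infty \to G$ be a homomorphism with dense image. Suppose $\Psi \in L^\infty(Z \times G)$ is invariant for $\rho \circ \omega$. For $f \in L^1(G)$ the function $(z, w) \mapsto \int \Psi(z, \rho(w)k) f(k) \, dk$ is invariant for $\omega$, and hence constant. Letting $f$ run through a countable dense set, we see that $\Psi(z, \cdot)$ is independent of $z$ and is invariant under left translation by a dense subgroup. So $\Psi$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:split}]
Regard $\omega$ as a cocycle on the orbit equivalence relation $\RR$ by setting $\omega(gz, z) = \omega_g(gz)$, and let $\RR_0$ be its kernel. This is the restriction of the skew product relation to $Z \times \{1\}$, so it is ergodic. Hopf's lemma, applied to $Z \times \{1\}$ and $Z \times \{a_i\}$ inside their union, gives $\psi_i$ in the full group of $\RR$ with $\omega(\psi_i z, z) = a_i$. These generate an action $\psi$ of $\F_\infty$ with $\omega(\psi_w z, z) = w$. It normalizes $\RR_0$, and $\RR$ is the disjoint union of the translates of $\RR_0$ by the maps $\psi_w$. Thus $\RR = \RR_0 \rtimes \F_\infty$ and $L(\RR) = L(\RR_0) \rtimes \F_\infty$.
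\end{proof}

\section{Brownian cocycles}\label{sec:brownian}

The Bernoulli shift of a nonamenable group has spectral gap, so the cut of Lemma \ref{lem:colors} is not available for it. We will instead exponentiate a Hilbert space cocycle in continuous time, following Section 3 of \cite{shlyakhtenko}. The input is the following result.

\begin{thm}[Corollary 2.8 in \cite{shlyakhtenko}]\label{thm:shlyakhtenko}
Let $\G$ be infinite and finitely presented, with finite symmetric generating set $S$. There are cocycles $c_j : \G \to \ell^2_\R(\G)$, $j \in S$, for the left regular representation, and a constant $C_0$, with the following properties. The matrix $(c_j(s))_{s, j \in S}$ is an element of $M_S(L\G)$ of rank $1 + \bet(\G)$, and in $C^*_{\max}(\G)$ we have
$$
\sum_{h \in \G} \Big( \sum_{s, j \in S} c_j(s)(h)^2 \Big) (1 - h)^*(1 - h) \leq C_0 \sum_{s \in S} (1 - s)^*(1 - s).
$$
\end{thm}

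The closure of the space of coboundaries has dimension $1$. Since $\beta > 0$, one of the $c_j$ is not a coboundary, and it is therefore unbounded \cite{bdhv}. We call it $c$, so that $c(gh) = c(g) + \lambda_g c(h)$, and we put $\mu(h) = \sum_{s \in S} c(s)(h)^2$. For every unitary representation $\pi$ of $\G$ and every vector $\xi$ we then have
\begin{equation}\label{eq:decay}
\sum_{h \in \G} \mu(h) \|\pi(h)\xi - \xi\|^2 \leq C_0 \sum_{s \in S} \|\pi(s)\xi - \xi\|^2 .
\end{equation}

\subsection{The construction}

Let $K \subset U(N)$ be a compact connected Lie group. Give its Lie algebra $\kk$ the real Hilbert--Schmidt inner product, and choose an orthonormal basis $X_1, \dots, X_d$. The matrix $\Delta = \sum_a X_a^2$ is negative semidefinite and commutes with $K$. We refer to \cite{revuzyor} for stochastic calculus.

Let $(W_h)_{h \in \G}$ be independent standard $\kk$-valued Brownian motions on the time interval $[0,1]$. They are defined on their path space $\WW$, with its filtration $(\FF_t)$. For $\xi \in \ell^2_\R(\G)$ put $W(\xi) = \sum_h \xi(h) W_h$, and let $V_g$ be the solution of the It\^o equation
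\begin{equation}\label{eq:sde}
dV_g = dW(c(g))\, V_g + \tfrac12 \|c(g)\|^2 \Delta V_g \, dt, \qquad V_g(0) = 1.
\end{equation}
This is Brownian motion on $K$ with speed $\|c(g)\|^2$. For $K = U(1)$ it is the Parthasarathy--Schmidt cocycle. Put
$$
B_h(t) = \int_0^t \Ad(V_h^{-1}) \, dW_h .
$$
As $\Ad(V_h^{-1})$ is orthogonal, L\'evy's theorem shows that the $B_h$ are independent standard Brownian motions for the filtration $(\FF_t)$.

\begin{lem}\label{lem:action}
There is a measure-preserving action of $\G$ on $\WW$ such that, at all times, $V_{gk} = V_g \sigma_g(V_k)$ and $\sigma_g(B_h) = B_{gh}$.
\end{lem}

\begin{proof}
Fix $g$. The processes $W_h' = \int \Ad(V_g^{-1}) \, dW_{gh}$ are independent standard Brownian motions, so they are the coordinates of a measure-preserving map $T_g : \WW \to \WW$. Write $\sigma_g(f) = f \circ T_g$. It\^o's formula for $U = V_g^* V_{gk}$ gives
\begin{align*}
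dU &= V_g^* \, dW(c(gk) - c(g)) \, V_{gk} + \tfrac12 \|c(gk) - c(g)\|^2 \Delta U \, dt \\
&= dW'(c(k)) \, U + \tfrac12 \|c(k)\|^2 \Delta U \, dt .
\end{align*}
By uniqueness for (\ref{eq:sde}) we have $U = \sigma_g(V_k)$. Consequently
$$
\sigma_g(\sigma_k(W_h)) = \int \Ad(V_{gk}^{-1}V_g) \Ad(V_g^{-1}) \, dW_{gkh} = \sigma_{gk}(W_h).
$$
As $\sigma_e$ is the identity, $\sigma$ is an action. Lastly $B_h = \sigma_h(W_e)$, which gives the second formula.
\end{proof}

\subsection{Descending to the Bernoulli shift}

Let $\BB$ be the $\sigma$-algebra generated by the paths $B_h$. By Lemma \ref{lem:action} it defines a factor of $\G \car \WW$ which is a Bernoulli shift with nonatomic base.

\begin{prop}\label{prop:strong}
Each $V_g(t)$ is $\BB$-measurable.
\end{prop}

\begin{proof}
Let $\Pi = 1 - \E(\,\cdot \mid \BB)$ on $L^2(\WW; M_N(\C))$, where matrices carry the Hilbert--Schmidt norm, and put $q_t(g) = \|\Pi V_g(t)\|^2$. On the relatively independent self-joining $\WW \times_\BB \WW$, with the diagonal action, the formula
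$$
(\pi_t(g)F)(w, w') = V_g(t)(w) \, \sigma_g(F)(w, w') \, V_g(t)(w')^*
$$
defines a unitary representation on matrix-valued $L^2$ functions. It satisfies $\|\pi_t(g)1 - 1\|^2 = 2q_t(g)$. Hence $q_t(g^{-1}) = q_t(g)$, and (\ref{eq:decay}) gives
\begin{equation}\label{eq:q}
\sum_h \mu(h) q_t(h) \leq C_0 \sum_{s \in S} q_t(s).
\end{equation}

Write $B_h = \sum_a B_h^a X_a$ and $\Delta_g = \frac12\|c(g)\|^2 \Delta$. Since $dW_h = \Ad(V_h)\, dB_h$, equation (\ref{eq:sde}) becomes
$$
V_g(t) = e^{t\Delta_g} + \sum_{h, a} c(g)(h) \int_0^t e^{(t-u)\Delta_g} \, (V_h X_a V_h^* V_g)(u) \, dB_h^a(u).
$$
The increments of the $B_h$ after time $u$ are independent of $\FF_u$. So if $H$ is $\FF_u$-measurable, then $\E(H \mid \BB)$ depends only on the paths $B_h$ up to time $u$. It follows, first for simple integrands and then by the It\^o isometry in general, that $\Pi$ may be taken under the integral sign. As $\Delta_g \leq 0$, we obtain
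$$
q_t(g) \leq \sum_{h,a} c(g)(h)^2 \int_0^t \|\Pi (V_h X_a V_h^* V_g)(u)\|^2 \, du .
$$
Compare $V_h X_a V_h^* V_g$ with the $\BB$-measurable function $\E(V_h \mid \BB) X_a \E(V_h^* V_g \mid \BB)$. All factors have operator norm at most $1$, and $V_h^* V_g = \sigma_h(V_{h^{-1}g})$, so
$$
\|\Pi (V_h X_a V_h^* V_g)(u)\|^2 \leq 2q_u(h) + 2q_u(h^{-1}g).
$$
We now sum over $g = s \in S$. The cocycle identity gives $c(s)(h) = -c(s^{-1})(s^{-1}h)$. As $S$ and $q_u$ are symmetric,
$$
\sum_{s,h} c(s)(h)^2 q_u(h^{-1}s) = \sum_h \mu(h) q_u(h).
$$
Together with (\ref{eq:q}) this yields
$$
\sum_{s \in S} q_t(s) \leq 4dC_0 \int_0^t \sum_{s \in S} q_u(s) \, du .
$$
By Gronwall's inequality $q_t(s) = 0$ for $s \in S$. The identity $V_{gk} = V_g\sigma_g(V_k)$ extends this to all of $\G$.
\end{proof}

\section{Compact ranges for the Bernoulli shift}\label{sec:compact}

By Proposition \ref{prop:strong}, $\omega_g = V_g(1)$ is a $K$-valued cocycle for the Bernoulli shift $(\WW, \BB)$. For an irreducible representation $\tau$ of $K$ on $\HH_\tau$, let $\pi_\tau(g) = \tau(\omega_g)\sigma_g$ act on $L^2(\BB; \HH_\tau)$. By the Peter--Weyl theorem, the Koopman representation of the skew product is a direct sum of copies of these representations.

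\begin{prop}\label{prop:mixing}
If $\tau$ is nontrivial, then $\pi_\tau(g) \to 0$ weakly as $\|c(g)\| \to \infty$.
\end{prop}

\begin{proof}
Let $\dot\tau$ be the derived representation. By Schur's lemma $\sum_a \dot\tau(X_a)^2 = -\kappa$ is a scalar, and $\kappa > 0$ because $K$ is connected. Note that $\|\dot\tau(X)\| \leq \sqrt\kappa \|X\|$ for $X \in \kk$.

For a step function $\phi : [0,1] \to \ell^2(\G; \kk)$ put
$$
e(\phi) = \exp\Big( i \sum_h \int_0^1 \ip{\phi_h}{dB_h} \Big).
$$
These functions span a dense subspace of $L^2(\BB)$, and $\sigma_g(e(\phi')) \overline{e(\phi'')} = e(\lambda_g \phi' - \phi'')$. It is therefore enough to show that $\E(\tau(\omega_g) e(\phi)) \to 0$, uniformly over all $\phi$ with $\sup_t \|\phi(t)\| \leq R$, for each $R$.

Consider the martingale
$$
M_t = \exp\Big( i \sum_h \int_0^t \ip{\phi_h}{dB_h} + \frac12 \int_0^t \|\phi\|^2 \, du \Big),
$$
which satisfies $|M_t| \leq e^{R^2/2}$, and let $m(t) = \E(\tau(V_g(t)) M_t)$. It\^o's formula gives
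$$
m'(t) = -\frac\kappa2 \|c(g)\|^2 m(t) + i\, \E\Big( \dot\tau\Big( \sum_h c(g)(h) \Ad(V_h)\phi_h \Big) \tau(V_g) M_t \Big).
$$
By the Cauchy--Schwarz inequality the last term has norm at most $\sqrt\kappa \|c(g)\| R e^{R^2/2}$. Integrating from $m(0) = 1$, we find
$$
\|\E(\tau(\omega_g) e(\phi))\| \leq \|m(1)\| \leq e^{-\kappa\|c(g)\|^2/2} + \frac{2Re^{R^2/2}}{\sqrt\kappa \, \|c(g)\|},
$$
and the right side tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bernoulli}]
Fix $g_n \in \G$ with $\|c(g_n)\| \to \infty$. Suppose first that $K$ is a Lie group. Proposition \ref{prop:mixing} and the mixing of the Bernoulli shift show that $g_n \to 0$ weakly on the functions of mean zero on the skew product. So the skew product is weakly mixing.

In general $K$ is a quotient of a countable product $K_0 \times \prod_{j \geq 1} K_j$, where $K_0$ is compact, connected, abelian and second countable, and the other factors are compact connected Lie groups. Moreover there is a continuous homomorphism $\rho : \R \to K_0$ with dense image. (See \cite{hofmannmorris} for both facts.) Weak mixing passes to factors, so we may assume that $K$ is this product.

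For $K_0$ take the cocycle $\rho(\widehat{c(g)})$ on the Gaussian action $\R^\G$, and for each $K_j$ take the cocycle constructed above. Their product is a cocycle into $K$ for a product of Bernoulli shifts, which is again a Bernoulli shift with nonatomic base. An irreducible representation $\tau$ of $K$ is a finite tensor product of irreducible representations of the factors, and $\pi_\tau$ decomposes accordingly. If $\tau$ is nontrivial, then one of the tensor factors of $\pi_\tau(g_n)$ tends weakly to zero, by Lemma \ref{lem:gaussian} or Proposition \ref{prop:mixing}. We conclude as in the Lie case.
\end{proof}

We close with examples in which none of these cocycles can be accounted for by finite quotients or linear representations. Let $H$ be Higman's group \cite{higman}, which is finitely presented and infinite, and has no nontrivial finite quotient. Let $\G$ be the quotient of the free product of $n$ copies of $H$ by $m \leq n - 2$ relators, and suppose that each copy has infinite image in $\G$. This is the case, for instance, when the relators satisfy the $C'(1/6)$ condition over the free product.

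A tuple $(\xi_1, \dots, \xi_n) \in \ell^2(\G)^n$ defines a cocycle on the free product which restricts to the coboundary of $\xi_j$ on the $j$th copy. This assignment is injective, and each relator imposes a condition of dimension at most $1$. Hence $\bet(\G) \geq n - m - 1 > 0$ (cf. \cite{petersonthom}). The group $\G$ has no proper subgroup of finite index, so it is not large, and by Malcev's theorem every homomorphism from $\G$ to a compact group is trivial. Both of our theorems nevertheless apply to it.

Because Theorem \ref{thm:large} allows an arbitrary base action, its conclusion also passes to orbit equivalent groups, which need not be finitely presented.

\begin{cor}
Let $\G$ be a finitely presented group with $\bet(\G) > 0$. If a countable group $\Lambda$ has a free ergodic action which is orbit equivalent to a free ergodic action of $\G$, then $\Lambda$ is measurably large.
\end{cor}

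\begin{proof}
Let both groups act on $X$ with the same orbits, and write $\ell x = \gamma(\ell, x)x$ for $\ell \in \Lambda$, where $\gamma(\ell, x) \in \G$. Let $p : Z \to X$ be the extension given by Theorem \ref{thm:large}. The formula $\ell z = \gamma(\ell, p(z))z$ defines a free action of $\Lambda$ on $Z$ with the same orbits as $\G$. The existence of an ergodic cocycle into $\F_\infty$ depends only on the orbit equivalence relation.
\end{proof}

\begin{rem}
Neither theorem holds for all nonamenable finitely presented groups. For an infinite group with property (T), every cocycle into a free group is a coboundary \cite{adamsspatzier}, and every cocycle for the Bernoulli shift into a compact group is cohomologous to a homomorphism \cite{popa07}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{adamsspatzier} S. Adams and R. Spatzier, \emph{Kazhdan groups, cocycles and trees}, Amer. J. Math. \textbf{112} (1990), 271--287.

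\bibitem{baumslagpride} B. Baumslag and S. J. Pride, \emph{Groups with two more generators than relators}, J. London Math. Soc. (2) \textbf{17} (1978), 425--426.

\bibitem{bdhv} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{connesweiss} A. Connes and B. Weiss, \emph{Property T and asymptotically invariant sequences}, Israel J. Math. \textbf{37} (1980), 209--210.

\bibitem{gaboriaulyons} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009), 533--540.

\bibitem{golodets} V. Ya. Golodets and S. D. Sinel'shchikov, \emph{Locally compact groups appearing as ranges of cocycles of ergodic $\Z$-actions}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 47--57.

\bibitem{higman} G. Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

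\bibitem{hofmannmorris} K. H. Hofmann and S. A. Morris, \emph{The structure of compact groups}, de Gruyter, 1998.

\bibitem{jonesschmidt} V. F. R. Jones and K. Schmidt, \emph{Asymptotically invariant sequences and approximate finiteness}, Amer. J. Math. \textbf{109} (1987), 91--114.

\bibitem{kechrismiller} A. S. Kechris and B. D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

\bibitem{lackenabychar} M. Lackenaby, \emph{A characterisation of large finitely presented groups}, J. Algebra \textbf{287} (2005), 458--473.

\bibitem{lackenabydetect} M. Lackenaby, \emph{Detecting large groups}, J. Algebra \textbf{324} (2010), 2636--2657.

\bibitem{mackey} G. W. Mackey, \emph{Ergodic theory and virtual groups}, Math. Ann. \textbf{166} (1966), 187--207.

\bibitem{parthasarathyschmidt} K. R. Parthasarathy and K. Schmidt, \emph{Positive definite kernels, continuous tensor products, and central limit theorems of probability theory}, Lecture Notes in Math. 272, Springer, 1972.

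\bibitem{petersonsinclair} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 249--272.

\bibitem{petersonthom} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem{popa07} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007), 243--295.

\bibitem{popa08} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008), 981--1000.

\bibitem{revuzyor} D. Revuz and M. Yor, \emph{Continuous martingales and Brownian motion}, 3rd ed., Springer, 1999.

\bibitem{schmidtbook} K. Schmidt, \emph{Cocycles on ergodic transformation groups}, Macmillan Company of India, 1977.

\bibitem{schmidtrigid} K. Schmidt, \emph{From infinitely divisible representations to cohomological rigidity}, in: Analysis, geometry and probability, Hindustan Book Agency, 1996, 173--197.

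\bibitem{shlyakhtenko} D. Shlyakhtenko, \emph{Vanishing of the first $L^2$-Betti number and $W^*$-equivalence}, preprint (2026), arXiv:2612.45955.

\bibitem{zimmeramen} R. J. Zimmer, \emph{Amenable ergodic group actions and an application to Poisson boundaries of random walks}, J. Funct. Anal. \textbf{27} (1978), 350--372.

\bibitem{zimmerbook} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
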